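# The homeomorphism group of a compact 3-manifold is a Hilbert manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Homeomorphism Group Problem in dimension three: the homeomorphism group of every compact 3-manifold is an absolute neighborhood retract (ANR), and hence is locally homeomorphic to $\ell^2$. The group of homeomorphisms fixing the boundary is even a uniform ANR. We show that this stronger property fails in every dimension $n\ge4$.

## 1. Introduction

Banakh and Belegradek [BB] determined the homeomorphism types of spaces of nonnegatively curved metrics on surfaces and of the associated diffeomorphism groups. The recognition theorems they use apply once a space is known to be an ANR. For diffeomorphisms of a closed manifold in the $C^\beta$ topology, $\beta\ge1$, this comes from exponential charts. In the $C^0$ topology those charts are unavailable, and one meets one of the oldest problems of infinite-dimensional topology.

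Let $M$ be a compact manifold of positive dimension. Let $H(M)$ be its homeomorphism group with the right-invariant metric $d(f,g)=\sup_x d(fx,gx)$. Let $H_\partial(M)$ be the subgroup fixing $\partial M$ pointwise.

**Homeomorphism Group Problem** ([AB], [We]; see also [BMSY]). *Is $H(M)$ an ANR? Equivalently, is it an $\ell^2$-manifold?*

The answer is yes in dimension 1 (Anderson), in dimension 2 (Mason [Ma], Luke and Mason [LM]), and for Hilbert cube manifolds (Ferry [Fe], and independently Toruńczyk). To my knowledge it was open for every compact manifold of dimension at least 3. The best general results were local contractibility (Černavskiĭ [Č], Edwards and Kirby [EK]) and the ANR property of the subgroup of PL homeomorphisms (see [KW], [GH]). Local contractibility does not imply the ANR property, even for metric linear spaces [Ca].

**Theorem A.** *For every compact 3-manifold $M$, the groups $H(M)$ and $H_\partial(M)$ are ANRs and $\ell^2$-manifolds.*

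We prove a stronger statement and determine the dimensions $n\ge3$ in which it holds. A *polyhedron* is a countable locally finite simplicial complex, with no bound on its dimension. A *$\delta$-patchwork* in a metric space $G$ over a polyhedron $B$ consists of an open cover $\{B_\alpha\}$ and continuous maps $f_\alpha:B_\alpha\to G$, $b\mapsto f_\alpha^b$, with $d(f^b_\alpha,f^b_\beta)\le\delta$ on overlaps. Consider the following property of $G$.

> **(P)** For every $\varepsilon>0$ there is $\delta>0$ such that, for every $\delta$-patchwork over any polyhedron $B$, some continuous $F:B\to G$ satisfies $d(F^b,f_\alpha^b)\le\varepsilon$ whenever $b\in B_\alpha$.

The essential point is that $\delta$ does not depend on $\dim B$.

Following Michael [Mi], $G$ is a *uniform ANR* if, whenever $G$ is isometrically embedded as a closed subset of a metric space, there is a retraction $r$ of a uniform neighborhood onto $G$ with $d(rz,z)\to0$ uniformly as $d(z,G)\to0$. Uniform ANRs are ANRs.

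**Theorem B.** *For a compact manifold $M$ of dimension $n\ge3$, the following are equivalent:*

1. *$n=3$;*
2. *$H_\partial(M)$ has property (P);*
3. *$H_\partial(M)$ is a uniform ANR.*

**Corollary C.** *Let $M$ be a closed 3-manifold.*

1. *$H_\partial(D^3)$ is homeomorphic to $\ell^2$, and $H(S^3)$ is homeomorphic to $O(4)\times\ell^2$.*
2. *$H(M)$ has the homotopy type of a CW complex and is homeomorphic to $\mathrm{Diff}(M)$ with its $C^\infty$ topology.*
3. *There is a homotopy $h_t:H(M)\to H(M)$ with $h_0=\mathrm{id}$ such that $h_t(f)$ is PL for all $f$ and all $t>0$.*
4. *The space of uniform limits of homeomorphisms of $M$ is an ANR.*
5. *The space of compatible distance functions on $S^3$ that are isometric to the round one, with the uniform topology, is homeomorphic to $\ell^2$.*

We do not decide whether $H(M)$ is an ANR for $n\ge4$. Theorem B rules out the uniform version there.

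**Method.** The transition maps $f_\alpha f_\beta^{-1}$ of a patchwork form a small cocycle. We make it trivial one handle at a time, using Kirby's torus trick [Ki] and Siebenmann's inversion [Si]. The difficulty is to fill the puncture of the torus for a whole cocycle at once, with no loss depending on the base. We do this using a complex of disjoint 2-spheres, which is contractible by an innermost disc argument of the kind used in [H2].

## 2. Preliminaries

We use the maximum norm on Euclidean spaces and put
$$Q(r)=\{|z|\le r\},\qquad A(r,s)=\{r<|z|<s\}.$$
A homeomorphism is *supported in* $Z$ if it is the identity outside $Z$. We use the following classical facts.

**(F1)** [Mo]. Compact 3-manifolds can be triangulated. An embedding of an open subset of $\mathbb R^3$ into $\mathbb R^3$ can be uniformly approximated by PL embeddings. The Schoenflies and annulus theorems hold in dimension 3. Thus finitely many disjoint, nested, bicollared spheres inside a cube can be carried to boundaries of concentric cubes by a homeomorphism supported in that cube.

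**(F2)** [EK, Theorem 5.1]. Let $C\subset O\subset\mathbb R^3$ with $C$ compact and $O$ open. To each embedding $e:O\to\mathbb R^3$ close to the inclusion one can assign, continuously in $e$, a homeomorphism that is supported in a fixed compact subset of $O$ and agrees with $e$ on $C$.

**(F3)** [Č], [EK]. For compact $M$, the group $H(M)$ is locally contractible. A local contraction of $H(\partial M)$ and a collar give a local section of $H(M)\to H(\partial M)$. So $H(M)$ is locally homeomorphic to $H_\partial(M)\times H(\partial M)$, and $H_\partial(M)$ is locally contractible. The group $H_\partial(D^3)$ is contractible by the Alexander trick.

**(F4)** [Ki], [EK]. Let $T=\mathbb R^m/100\mathbb Z^m$ and $*=(50,\dots,50)$. There is an immersion $\iota:T\setminus\{*\}\to\{|y|<3\}\subset\mathbb R^m$ that is the identity on $\{|y|\le2\}$.

**Cocycles.** Let $X$ be a metrized 3-manifold without boundary and let $W\subset X$ be open. A *cocycle on $W$* over a polyhedron $B$ consists of an open cover $\{B_\alpha\}$ and continuous maps
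$$(B_\alpha\cap B_\beta)\times W\to X,\qquad (b,z)\mapsto g^b_{\alpha\beta}(z),$$
injective in $z$, such that $g^b_{\alpha\alpha}(z)=z$ and
$$g^b_{\alpha\beta}\big(g^b_{\beta\gamma}(z)\big)=g^b_{\alpha\gamma}(z)$$
whenever the left side is defined. If $W=X$, these maps are homeomorphisms.

The *size* of $g$ is $\sup d(g^b_{\alpha\beta}z,z)$. A $\delta$-patchwork of homeomorphisms has the cocycle $f_\alpha f_\beta^{-1}$, of size at most $\delta$.

To *refine* a cocycle or patchwork is to pass to an open cover $\{B'_a\}$ with chosen inclusions $B'_a\subset B_{\alpha(a)}$, and to restrict. This does not increase sizes. In Sections 3–6, no size bound depends on $B$ or on its cover.

## 3. Nested spheres

The first lemma and its proof are adapted from Uspenskij's selection theorem [Us].

**Lemma 3.1.** *Let $B$ be a polyhedron and $V$ a set. For each $b\in B$, let $C_b$ be a nonempty contractible simplicial complex with vertices in $V$. Suppose that $\{b:s\in C_b\}$ is open for every finite $s\subset V$. Then $B$ has a locally finite open cover $\{O_v\}_{v\in V}$ such that $\{v:b\in O_v\}$ is a simplex of $C_b$ for every $b$.*

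*Proof.* We construct locally finite open covers $\omega_1,\omega_2,\dots$ and nonempty finite complexes $L_U$, for $U\in\omega_j$, with two properties. Members of different covers are regarded as distinct.

- (i) $L_U\subset C_b$ for all $b\in\overline U$.
- (ii) The union of the $L_{U'}$, over members $U'$ of earlier covers that meet $U$, lies in $L_U$ and contracts in it.

Given the earlier covers and a point $b$, the union of the $L_{U'}$ with $b\in\overline{U'}$ is a finite subcomplex of $C_b$. It contracts in a nonempty finite subcomplex $L\subset C_b$. Choose a neighborhood of $b$ that misses all the other $U'$ and on whose closure $L\subset C_{b'}$. A locally finite refinement of these neighborhoods is the next cover.

Next we find families $\mu_j$ of pairwise disjoint open sets, with $\mu_j$ refining $\omega_j$, that together cover $B$. Partition the indices into blocks $J_k$ of size $k+1$, for $k\ge0$. For each $k$, subdivide $B$ so that its stars refine every $\omega_j$ with $j\in J_k$. For $i=0,\dots,k$, take the open stars, in the barycentric subdivision, of the barycenters of the $i$-simplices. These are $k+1$ disjoint families covering the original $k$-skeleton.

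For $W\in\mu_j$ choose $U(W)\in\omega_j$ containing $W$, and call $j$ the level of $W$. In the nerve $K$ of the resulting cover, the vertices of any simplex have distinct levels. We map $K$ to the full simplex on $V$, level by level, so that each simplex with highest vertex $W$ goes into $L_{U(W)}$. This is possible by (ii): the map on the lower link of $W$ is null-homotopic in $L_{U(W)}$, so it extends over the cone.

Compose with a partition of unity map $B\to K$. By (i), the composite $y$ satisfies $y(b)\in|C_b|$. Let $O_v$ be the set where the $v$-coordinate of $y$ is positive. This cover is locally finite because $B$ is locally compact and $y$ takes compact sets into finite complexes. ∎

For the rest of this section and the next, $X$ has a chart containing $Q(10)$. A cocycle on $X\setminus Q(1)$ is *admissible* if its maps move points of $Q(9)\setminus Q(1)$ by at most $1/2$ in the chart and send $X\setminus Q(9)$ into $X\setminus Q(8)$. Every cocycle of sufficiently small size is admissible.

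A sphere in $\mathbb R^3\setminus\{0\}$ *encloses* $0$ if $0$ lies in its bounded complementary component. Equivalently, its class in $H_2(\mathbb R^3\setminus\{0\};\mathbb Z/2)$ is nonzero.

**Lemma 3.2 (nested spheres).** *Let $g$ be admissible. After refinement, the cover is locally finite and there are PL spheres $S_\alpha\subset A(3,6)$ enclosing $0$ such that*
$$g^b_{\alpha\beta}(S_\beta)\cap S_\alpha=\varnothing\qquad(\alpha\ne\beta,\ b\in B_\alpha\cap B_\beta).$$

*Proof.* For $b\in B_\alpha$ put
$$U^b_\alpha=\{z\in A(3,6):g^b_{\beta\alpha}(z)\in A(4,5)\text{ for some $\beta$ with }b\in B_\beta\}.$$
This condition is open in $(b,z)$. We have $A(4,5)\subset U^b_\alpha\subset A(3.5,5.5)$, and the cocycle identity gives $g^b_{\beta\alpha}(U^b_\alpha)=U^b_\beta$.

Let $V$ be the set of pairs $(\alpha,S)$, where $S\subset A(3,6)$ is a PL sphere enclosing $0$. We use actual spheres, not isotopy classes. A finite set $\{(\alpha_i,S_i)\}$ is a simplex of $C_b$ if
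$$b\in B_{\alpha_i},\qquad S_i\subset U^b_{\alpha_i},\qquad g^b_{\alpha_i\alpha_j}(S_j)\cap S_i=\varnothing\quad(i\ne j).$$
By compactness these conditions are open in $b$. By Lemma 3.1 it suffices to show that $C_b$ is contractible.

Fix $b$ and an index $\alpha_0$ with $b\in B_{\alpha_0}$, and put $U=U^b_{\alpha_0}$. Each vertex $(\alpha,S)$ of $C_b$ gives a sphere $g^b_{\alpha_0\alpha}(S)\subset U$ enclosing $0$. Vertices span a simplex exactly when these spheres are pairwise disjoint. Every PL sphere $S\subset U$ enclosing $0$ gives a vertex $(\alpha_0,S)$, so $C_b$ is nonempty.

Let $L$ be a finite subcomplex. We deform its inclusion through simplicial maps $L\to C_b$. Write $\Sigma_v\subset U$ for the sphere currently assigned to a vertex $v$ of $L$. Adjacent vertices will always have disjoint spheres. The following move gives a contiguous, hence homotopic, map:

> Replace $\Sigma_v$ by a PL sphere in $U$ that encloses $0$ and misses both $\Sigma_v$ and the spheres of all neighbors of $v$ in $L$.

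First make all the spheres PL. For a vertex $(\alpha,S)$, take a close parallel copy of $S$ and apply to it a close PL approximation of $g^b_{\alpha_0\alpha}$, given by (F1). This is an allowed move.

Now let $R\subset A(4,5)$ be a generic small translate of $\partial Q(4.5)$. Each $\Sigma_v$ crosses $R$ in finitely many disjoint circles. If there are any circles, consider all pairs $(v,\Delta)$ where $\Delta\subset R$ is a disc bounded by a circle of $R\cap\Sigma_v$. Choose a pair with $\Delta$ minimal under inclusion.

By minimality, $\Delta\cap\Sigma_v=\partial\Delta$. Also $\Delta$ misses $\Sigma_w$ for every neighbor $w$ of $v$. Indeed, $\Sigma_w$ misses $\partial\Delta$, so any of its circles meeting $\Delta$ would bound a smaller disc.

Surger $\Sigma_v$ along $\Delta$ and push the result off $\Sigma_v$, toward the side containing $\Delta$. We obtain two PL spheres in an arbitrarily small neighborhood of $\Sigma_v\cup\Delta$. They lie in $U$, they miss $\Sigma_v$ and its neighbors, and each crosses $R$ in fewer circles than $\Sigma_v$ does. Their mod 2 homology classes sum to $[\Sigma_v]\ne0$, so one of them encloses $0$. Replace $\Sigma_v$ by that one.

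After finitely many moves, all the spheres miss $R$. The image of $L$ then lies in the star of the vertex $(\alpha_0,R)$. Thus every finite subcomplex contracts in $C_b$, and $C_b$ is contractible. ∎

For fixed $\alpha$ and $b$, the spheres $g^b_{\alpha\beta}(S_\beta)$ are bicollared, pairwise disjoint, and enclose $0$. So they bound nested closed balls $D^b_{\alpha\beta}$, with
$$Q(2)\subset D^b_{\alpha\beta}\subset\operatorname{int}Q(7).$$
The ball $D_\alpha=D^b_{\alpha\alpha}$ does not depend on $b$. Moreover,
$$g^b_{\alpha\beta}\big(X\setminus D^b_{\beta\gamma}\big)=X\setminus D^b_{\alpha\gamma}.\tag{1}$$
Indeed, the left side misses $\partial D^b_{\alpha\gamma}$ by injectivity. Each component of $X\setminus D^b_{\beta\gamma}$ contains a point outside $Q(9)$, whose image lies outside $Q(8)$. This gives one inclusion, and exchanging $\alpha$ and $\beta$ gives the other.

## 4. Filling a hole

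**Lemma 4.1 (existence).** *Let $g$ be an admissible cocycle on $X\setminus Q(1)$. After refinement there is a cocycle $\hat g$ on $X$ that equals $g$ outside $Q(8)$ and maps $Q(8)$ into $Q(9)$.*

*Proof.* Apply Lemma 3.2 and shrink the cover to a closed cover $F_\beta\subset B_\beta$. Put
$$Z^b_\alpha=\bigcup_{\beta:\,b\in F_\beta}D^b_{\alpha\beta}.$$
By (1), $g^b_{\alpha\beta}$ maps $X\setminus Z^b_\beta$ homeomorphically onto $X\setminus Z^b_\alpha$.

We claim that each $b_0\in B_\alpha$ has an open neighborhood $N\subset B_\alpha$ and a homeomorphism over $N$,
$$u_N:\{(b,z):b\in N,\ z\notin Z^b_\alpha\}\longrightarrow N\times(X\setminus\{0\}),$$
that is the identity for $z\notin Q(7)$.

Let $\beta_1,\dots,\beta_p$ be the indices with $b_0\in F_{\beta_i}$. Choose $N$ inside all the $B_{\beta_i}$ and disjoint from all other $F_\beta$. For $b$ near $b_0$, the map $g^b_{\alpha\beta_i}g^{b_0}_{\beta_i\alpha}$ is close to the inclusion on a neighborhood of $\partial D^{b_0}_{\alpha\beta_i}$. Apply (F2) in disjoint neighborhoods of these spheres, and then apply (F1). After shrinking $N$, we get homeomorphisms supported in $Q(7)$, continuous in $b$, that carry each $D^b_{\alpha\beta_i}$ to a fixed cube $Q(\rho_i)$ with $0<\rho_i<7$.

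So to prove the claim we may assume that $Z_\alpha^b=Q(\rho(b))$, where
$$\rho(b)=\max\{\rho_i:b\in F_{\beta_i}\}.$$
The set $\{(b,t):t\le\rho(b)\}$ is closed in $N\times\mathbb R$. Let $c(b,t)$ be the distance to it in a product metric. For $t>\rho(b)$ we have $0<c(b,t)\le t-\rho(b)$. Hence
$$\lambda(b,t)=7\exp\Big(-\int_t^7\frac{ds}{c(b,s)}\Big)$$
is continuous, strictly increasing in $t$, and maps $(\rho(b),7]$ onto $(0,7]$. By monotonicity its fiberwise inverse is jointly continuous. The radial map $z\mapsto\lambda(b,|z|)z/|z|$ proves the claim.

Refine to the cover by these neighborhoods and set
$$\hat g_{NN'}=u_N\,g_{NN'}\,u_{N'}^{-1}.$$
This is a cocycle of homeomorphisms of $X\setminus\{0\}$ that equals $g$ outside $Q(8)$. It maps $Q(8)\setminus\{0\}$ into $Q(9)$, because the inverse maps send $X\setminus Q(9)$ into $X\setminus Q(8)$.

Extend by $\hat g(0)=0$. To check continuity, let $(b_j,z_j)\to(b,0)$ and suppose that $\hat g^{b_j}_{NN'}(z_j)\to z\ne0$ along a subsequence. Applying $\hat g_{N'N}$ gives $z_j\to\hat g^b_{N'N}(z)\ne0$, a contradiction. ∎

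**Lemma 4.2 (uniqueness).** *Let $X$ be closed. Let $g,g'$ be cocycles on $X$, over the same cover, whose restrictions to $X\setminus Q(1)$ agree and are admissible. After refinement there are continuous maps $w_\alpha:B_\alpha\to H(X)$, with values supported in $Q(7)$, such that $g'_{\alpha\beta}=w_\alpha g_{\alpha\beta}w_\beta^{-1}$.*

*Proof.* Apply Lemma 3.2. We must solve
$$w_\alpha=g'_{\alpha\beta}\,w_\beta\,g_{\beta\alpha}.\tag{2}$$
Over a subset of $B_\beta$, any continuous choice of $w_\beta$ determines a unique solution. If $w^b_\beta$ is supported in $D_\beta$, then $w^b_\alpha$ is supported in $D^b_{\alpha\beta}$. This follows from (1), since $g=g'$ outside $D_\beta$.

Subdivide $B$ so that the closed star of each vertex $v$ lies in some $B_{\alpha(v)}$. Over a simplex $\sigma$, the balls indexed by the $\alpha(v)$, $v\in\sigma$, are nested. Their order is constant over $\sigma$, since their boundaries move continuously and stay disjoint. Let $\alpha(\sigma)$ be the index of the outermost ball.

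We solve (2) by induction on skeleta, requiring that over each $\sigma$ the map $w_{\alpha(\sigma)}$ be supported in $D_{\alpha(\sigma)}$. On a proper face $\tau$ of $\sigma$, the map $w^b_{\alpha(\sigma)}$ already defined is supported in
$$D^b_{\alpha(\sigma)\alpha(\tau)}\subset D_{\alpha(\sigma)}.$$
Thus it maps $\partial\sigma$ into the contractible group $H_\partial(D_{\alpha(\sigma)})$, and it extends over $\sigma$. Every resulting $w_\alpha^b$ is supported in some $D^b_{\alpha\beta}\subset Q(7)$. ∎

## 5. Trivializing a cocycle on a handle

Write $\mathbb R^3=\mathbb R^k\times\mathbb R^m$ and $z=(x,y)$. The coordinate in a zero-dimensional factor has norm $0$.

**Lemma 5.1 (torus trick).** *Let $m\ge1$ and $s,\eta>0$. There is $\delta>0$ with the following property. Let $g$ be a cocycle on $\{|y|<4\}\subset\mathbb R^3$, of size at most $\delta$, that is the identity where $|x|\ge s$. After refinement there is a cocycle $g^+$ on $\mathbb R^3$, of size at most $\eta$, that equals $g$ on $\{|y|\le1\}$ and is the identity on $\{|x|\ge10s\}\cup\{|y|\ge12\}$.*

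*Proof.* Rescaling $x$, assume $s=1$. Take $T,*,\iota$ from (F4). Give $X=\mathbb R^k\times T$ the quotient maximum metric, and put $I=\mathrm{id}\times\iota$. In Steps 1 and 2, the cubes $Q(r)\subset X$ are centered at $(0,*)$. We use constants $\eta_2,\eta_1,\delta<1/4$, chosen in that order, with $\delta<\eta_1$.

*Step 1: pull back.* By compactness and translation invariance in $x$, we can choose $\eta_1$ and then $\delta$ so that the following hold at every $z=(x,y)$ with $d(y,*)\ge1$:

- $I$ is injective on the open $2\eta_1$-ball about $z$;
- the image of the open $\eta_1$-ball about $z$ contains the closed $\delta$-ball about $I(z)$.

For $d(y,*)>1$, let $g^*_{\alpha\beta}(z)$ be the unique point of that $\eta_1$-ball with image $g_{\alpha\beta}(Iz)$. These maps are continuous. The first condition gives their injectivity and the cocycle identity.

They fix the points with $|x|\ge1$. They also preserve the condition $|x|<1$, because $g$ does so on the image of $I$, by injectivity. Extending by the identity over $\{|x|>1\}$ therefore gives an admissible cocycle $g^*$ on $X\setminus Q(1)$, of size at most $\eta_1$. It equals $g$ on $\{|y|\le1\}$.

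*Step 2: fill and shrink the hole.* Lemma 4.1 gives a cocycle $\hat g$ on $X$. Let $\kappa$ be a radial homeomorphism supported in $Q(10)$ with $\kappa(Q(9))\subset Q(\eta_2/2)$. It depends only on $\eta_2$.

For $z\in Q(8)$, both $\kappa z$ and $\kappa\hat gz$ lie in $Q(\eta_2/2)$. For other $z$ we have $d(z,\hat gz)\le\eta_1$. Since $\kappa$ is uniformly continuous, $\kappa\hat g\kappa^{-1}$ has size at most $\eta_2$ when $\eta_1$ is small enough. It equals $g$ on $\{|y|\le1\}$ and is the identity on $\{|x|\ge10\}$.

*Step 3: lift and compress.* Lift each map along $\mathbb R^3\to X$, taking the unique lift that moves points by at most $\eta_2$. By uniqueness the lifts form a cocycle $\tilde g$.

Fix a radial homeomorphism $\gamma:\mathbb R^3\to\{|z|<12\}$ that is the identity for $|z|\le11$ and satisfies $|\gamma z|\le|z|$. We have $|\gamma z-\gamma z'|\to0$ as $|z|\to\infty$ with $|z-z'|\le1$. Hence $\gamma\tilde g\gamma^{-1}$ extends by the identity to a cocycle $g^+$ on $\mathbb R^3$. Since $\gamma$ is uniformly continuous, $g^+$ has size at most $\eta$ when $\eta_2$ is small enough.

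The map $\gamma^{-1}$ does not decrease $|x|$, so $g^+$ is the identity for $|x|\ge10$. If $|x|\le10$ and $|y|\le1$, then $z$ and $\tilde gz$ have norm at most $11$, so $g^+z=gz$. ∎

**Proposition 5.2.** *Let $M$ be a closed 3-manifold with a chart $\mathbb R^k\times\mathbb R^m\subset M$, and let $s=1/200$. For every $\eta>0$ there is $\delta>0$ with the following property.*

*Let $(f_\alpha)$ be a $\delta$-patchwork in $H(M)$ whose cocycle $g$ is the identity on the subset $\{|x|\ge s\}$ of the chart. After refinement there are continuous maps $w_\alpha:B_\alpha\to H(M)$, with values supported in $Q(7)$, such that $(w_\alpha f_\alpha)$ is an $\eta$-patchwork. Its cocycle equals $g$ outside $Q(1)$ and is the identity on $\{|y|<1/24\}$.*

*Proof.* By Lemma 4.2, it suffices to construct a cocycle $g'$ on $M$, of size at most $\eta$, with the last two properties. If $m=0$ and $\delta$ is small, then $g$ preserves the chart. In that case take $g'$ to be the identity on the chart and $g$ elsewhere.

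Let $m\ge1$. Each cocycle constructed below has size tending to $0$ with $\delta$, independently of $B$.

The restriction of $g$ to $\{|y|<4\}$ is small in the chart metric, since it is the identity outside a bounded set. Lemma 5.1 gives a cocycle $g^+$. Consider the involution
$$J(x,y)=\Big(x,\frac{y}{2|y|^2}\Big),$$
which is Lipschitz on $\{|y|\ge1/16\}$. The cocycle $h=Jg^+J$ on $\{0<|y|<4\}$ is small. It is the identity for $|y|\le1/24$, so it extends by the identity over $y=0$. It is also the identity for $|x|\ge10s$.

Apply Lemma 5.1 to $h$, with $10s$ in place of $s$. The result $h^+$ is supported in the compact $J$-invariant set
$$\{|x|\le\tfrac12,\ \tfrac1{24}\le|y|\le12\}.$$
So $g''=Jh^+J$, extended by the identity, is a small cocycle on $\mathbb R^3$ supported in the same set. It equals $g^+$ for $|y|\ge1/2$, and therefore equals $g$ for $1/2\le|y|\le1$. For $|x|\ge1/2$, both $g''$ and $g$ are the identity. Thus $g''=g$ on $A(1/2,1)$.

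Define $g'=g''$ on $\operatorname{int}Q(1)$ and $g'=g$ on $M\setminus Q(1/2)$. When the sizes are small, any point and its image lie together in one of these two sets. Hence the cocycle identity holds for $g'$, and it implies that the maps are homeomorphisms. ∎

## 6. Dimension three

### Property (P) for closed manifolds

Let $M$ be a closed 3-manifold and $\varepsilon>0$. Triangulate $M$ so that stars have diameter less than $\varepsilon/5$. We first choose charts and open neighborhoods $O_k$ of the skeleta $M^{(k)}$, independently of any patchwork. Put $O_{-1}=\varnothing$.

Given $O_{k-1}$, let $\sigma$ be a $k$-simplex. The open star of its barycenter in the barycentric subdivision is a copy of $\mathbb R^k\times\mathbb R^{3-k}$. It meets $M^{(k)}$ in $\operatorname{int}\sigma=\mathbb R^k\times0$. These stars are disjoint for distinct $k$-simplices.

The compact set $\sigma\setminus O_{k-1}$ lies in $\{|x|<r\}$ for some $r$. For small $t$ we then have $\{r\le|x|\le2r,\ |y|\le t\}\subset O_{k-1}$. Reparametrize the box $\{|x|<2r,\ |y|<t\}$ radially in each factor. This gives a chart $E_\sigma=\mathbb R^k\times\mathbb R^{3-k}$ that contains $\sigma\setminus O_{k-1}$ and satisfies $\{|x|\ge1/200\}\subset O_{k-1}$.

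Form $O_k$ by removing from $O_{k-1}$ the unit cubes of these charts, and then adding their subsets $\{|y|<1/24\}$. This is an open neighborhood of $M^{(k)}$. In particular $O_3=M$.

Now take a $\delta$-patchwork. Apply Proposition 5.2 to the charts one at a time, in order of increasing $k$. There are finitely many charts, so choosing the constants in reverse order gives a single $\delta\le\varepsilon/5$ for which every application is possible. After stage $k$ the cocycle is the identity on $O_k$, which supplies the hypothesis for the next stage.

At the end the cocycle is the identity on $M$. The modified maps therefore agree on overlaps and define a continuous $F:B\to H(M)$. Within one stage the modifications have disjoint supports of diameter less than $\varepsilon/5$. Hence
$$d(F^b,f^b_\alpha)\le4\varepsilon/5+\delta\le\varepsilon$$
for every original index $\alpha$ with $b\in B_\alpha$. This proves (P).

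We record one addendum. If all the $f_\alpha^b$ are supported in a set $Z$, then $F$ can be chosen supported in the $\varepsilon$-neighborhood of $Z$. Indeed, we may skip any chart on which all the current maps are the identity. Each stage then enlarges the common support by less than $\varepsilon/5$.

### Property (P) with boundary

Property (P) does not depend on the choice of compatible metric on $M$. Give the double of $M$ a Riemannian metric that is a product on a bicollar $\partial M\times[-1,1]$, with $M$ on the side $t\le0$. Extend a patchwork in $H_\partial(M)$ by the identity.

For $\varepsilon<1/4$ and small $\delta$, we obtain an $\varepsilon$-approximation $F$ supported in $M_\varepsilon=M\cup(\partial M\times[0,\varepsilon])$. It moves points of $\partial M\times[0,\varepsilon]$ by at most $\varepsilon$. By continuity and a partition of unity, there is a continuous $\lambda:B\to(0,\varepsilon)$ such that $F^b$ moves points of $\partial M\times[-\lambda(b),\varepsilon]$ by at most $2\varepsilon$.

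Let $\kappa^b:M\to M_\varepsilon$ stretch $[-\lambda(b),0]$ affinely onto $[-\lambda(b),\varepsilon]$ and be the identity elsewhere. It moves points by at most $\varepsilon$. Then $(\kappa^b)^{-1}F^b\kappa^b$ lies in $H_\partial(M)$. It is within $\varepsilon$ of $F^b$ off $\partial M\times[-\lambda(b),0]$, and within $6\varepsilon$ on it. This gives a $7\varepsilon$-approximation and proves (1)⇒(2) in Theorem B.

### Equivalence of (2) and (3) in Theorem B

Put $G=H_\partial(M)$, in any dimension. Assume (P), and let $G$ be closed in a metric space $Z$. Choose $\varepsilon_j\downarrow0$ and corresponding constants $\delta_j\le\varepsilon_j$, strictly decreasing.

Cover $Z_j=\{z:d(z,G)<\delta_j/2\}$ by countably many $\delta_j/2$-balls centered in the separable space $G$. Every countable open cover of a metric space has a countable star-finite open refinement. The nerve of such a refinement is a polyhedron. Assigning to each open vertex star the center of a corresponding ball gives a $\delta_j$-patchwork. By (P) and a partition of unity, there are continuous maps
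$$r_j:Z_j\to G,\qquad d(r_jz,z)\le2\varepsilon_j.$$

By (F3), if $\varepsilon_1$ is small, the closed $4\varepsilon_1$-ball about $1\in G$ has a homotopy $c_t$ in $G$ with $c_0(h)=1$ and $c_1(h)=h$. Replacing it by $c_t(h)c_t(1)^{-1}$, we may assume $c_t(1)=1$. Then $c_t(h)\to1$ uniformly in $t$ as $h\to1$.

On the layer $\delta_{j+3}/2\le d(z,G)\le\delta_{j+2}/2$, define
$$r(z)=c_t\big(r_{j+1}(z)r_j(z)^{-1}\big)\,r_j(z).$$
Here $t$ is the affine function of $d(z,G)$ that equals $0$ at the outer end and $1$ at the inner end. The formulas agree on adjacent layers. By right invariance of the metric, $d(rz,z)\to0$ uniformly as $d(z,G)\to0$. Extending by the identity on $G$ gives the required retraction.

Conversely, let $G$ be a uniform ANR. Embed it isometrically as a closed subset of a normed space (Arens–Eells), with uniform retraction $r$. Given a sufficiently fine patchwork and a subordinate partition of unity $(\lambda_\alpha)$, the map $r(\sum\lambda_\alpha f_\alpha)$ verifies (P). ∎

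### Proof of Theorem A

We have shown that $H_\partial(M)$ is an ANR. The group $H(\partial M)$ is an ANR by [LM]. Being an ANR is a local property, so $H(M)$ is an ANR by (F3).

Both groups are Polish. Neither is locally compact, since the homeomorphisms supported in a small ball are not equicontinuous. A Polish ANR group that is not locally compact is an $\ell^2$-manifold [DT]. ∎

### Proof of Corollary C

ANRs have CW homotopy type, and homotopy equivalent $\ell^2$-manifolds are homeomorphic [He]. By Cerf [Ce] and Hatcher [H1], the inclusions $\mathrm{Diff}(M)\to H(M)$ and $O(4)\to\mathrm{Diff}(S^3)$ are weak equivalences. The separable Fréchet manifold $\mathrm{Diff}(M)$ is an $\ell^2$-manifold. Together with Theorem A and the Alexander trick, these facts give (1) and (2).

Every homeomorphism of $M$ is isotopic to a PL one, by Moise's approximation theorem and (F3). In this situation Geoghegan and Haver [GH] prove that, if $H(M)$ is an $\ell^2$-manifold, then it and its PL subgroup form an $(\ell^2,\ell^2_f)$-manifold pair. Here $\ell^2_f$ is the space of finitely supported sequences. The PL subgroup is therefore homotopy dense, which is (3).

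The space in (4) is the completion of $H(M)$ in the supremum metric. The completion of a uniform ANR is an ANR [Sa].

The space $\mathcal D$ in (5) is $O(4)\backslash H(S^3)$, via $h\mapsto h^*d$. The inverse of this bijection is continuous: if $h_j^*d\to h^*d$, then the maps $h_jh^{-1}$ subconverge uniformly to an isometry. By Gleason's theorem, the quotient map is a principal $O(4)$-bundle. So $\mathcal D$ is a contractible ANR, covered by open sets $U$ for which $U\times O(4)$ is an $\ell^2$-manifold.

By Toruńczyk's criterion [BRZ, Chapter 1], a Polish ANR is an $\ell^2$-manifold exactly when every sequence of maps from the Hilbert cube can be approximated, with respect to any open cover, by a sequence with locally finite images. This property passes from $U\times O(4)$ to $U$, since $O(4)$ is compact. Hence $\mathcal D$ is a contractible $\ell^2$-manifold, proving (5). ∎

## 7. Failure of (P) for $n\ge4$

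It remains to prove (2)⇒(1) in Theorem B. The construction is a parametrized analogue of iterated Bing doubling, suggested by Watanabe's clasper families [Wa]. Fix $n\ge4$ and an integer $N\ge4$.

**Step 1: a tower of open sets.** For a binary word $u$ of length $|u|=i\le N$, let $I_u\subset(0,1)$ be the corresponding open dyadic interval of length $2^{-i}$. Put $C_u=I_u\times(-1,1)^{n-2}$.

Let $\Sigma_u$ be the round 2-sphere in the $(z_1,z_2,z_n)$-space with radius $2^{-i-2}$ and center $(\text{midpoint of }I_u,\,0,\,i)$. We will choose thin open tubular neighborhoods $T_u\subset C_u\times(i-\frac12,i+\frac12)$ of these spheres. Set
$$P_i=\{z_n<i\}\cup\bigcup_{|u|=i}T_u.$$
Then $P_{i-1}\subset\{z_n<i\}\subset P_i$. There is a homotopy equivalence
$$q_i:P_i\to\bigvee_{|u|=i}S^2_u.$$
It collapses the half-space, projects each $T_u$ to $\Sigma_u$, and collapses the closed southern hemispheres. As base point we use the south pole $o$ of $\Sigma_\varnothing$.

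**Step 2: loops of embeddings.** Let $v=u0$ or $u1$ have length $i$, and suppose $T_v$ has been chosen. The open set
$$Y_v=\big(C_v\times(i-1,i)\big)\cup T_v\subset P_i$$
meets $\Sigma_u$ in an open disc. We construct a smooth isotopy $\phi_v^t$, $0\le t\le1$, compactly supported in $Y_v$, such that:

- (a) $\phi^0_v=\mathrm{id}$, and $\phi^1_v$ is the identity near $\Sigma_u$;
- (b) the loop $t\mapsto q_i\phi_v^t|_{\Sigma_u}$, based at the constant map, is nonzero in $\pi_1(\Omega^2S^2_v)=\pi_3(S^2_v)$.

Identify $T_v$ with $\Sigma_v\times\mathbb R^{n-2}$ over $\Sigma_v$. Let $\Delta$ be a small open round disc about the south pole of $\Sigma_v$, and consider the 3-ball
$$E=(\Sigma_v\setminus\Delta)\times[0,1]\times\{0\}.$$
Its boundary consists of two caps $E_0,E_1$, at heights $r=0,1$, and the tube $\partial\Delta\times[0,1]\times\{0\}$. Round the corners symmetrically about the polar axis. Define a loop of embeddings of $\Sigma_u$ by four moves.

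1. Push a thin finger of $\Sigma_u$ through $Y_v$ to an interior point of $E_0$, staying away from the tube, and then push it across $E$. The image is now the connected sum $\Sigma_u\#\partial E$.
2. Rotate $E_1$ about the polar axis through two full turns. Keep $E_0$ fixed and let the twist accumulate in the middle part $1/4\le r\le3/4$ of the tube. This changes only the parametrization.
3. Untwist the tube by the belt trick. Since $n\ge4$, two coordinates near the south pole and one unused normal coordinate identify the middle part with $S^1\times[\frac14,\frac34]\subset\mathbb R^3\times[\frac14,\frac34]$. The twist is $(\xi,r)\mapsto(A(r)\xi,r)$, where $A$ is twice the generator of $\pi_1SO(3)=\mathbb Z/2$. A null-homotopy of $A$ returns the embedding to its state before move 2.
4. Reverse move 1.

Move 3 takes place over the southern hemisphere, where $q_i$ is constant. After applying $q_i$, our loop is therefore conjugate to the loop in move 2. That loop is constant outside $E_1$, and on $E_1$ it rotates a degree $\pm1$ map twice. The $J$-homomorphism $\pi_1SO(2)\to\pi_3S^2$ is an isomorphism, so the class is $\pm2$ times the Hopf class.

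Isotopy extension gives an ambient isotopy satisfying (b), whose final map fixes $\Sigma_u$. The normal derivative of that map is a compactly supported map from the disc $\Sigma_u\cap Y_v$ to $GL(n-2)$. It is null-homotopic because $\pi_2GL(n-2)=0$. By uniqueness of tubular neighborhoods, a further isotopy in $Y_v$ fixing $\Sigma_u$ achieves (a).

We proceed by descending length, choosing $T_u$ so thin that $\phi^1_{u0}$ and $\phi^1_{u1}$ fix it pointwise.

**Step 3: a patchwork.** The homeomorphism $c_v=\phi_v^1$ is supported in $Y_v\setminus P_{|v|-1}$. These sets are pairwise disjoint and have diameter at most $2$. So every element of the group generated by the $c_v$ moves points by at most $2$. Also $c_v$ commutes with $\phi^t_{v'}$ whenever $v'\ne v$ and $|v'|\le|v|$, since their supports are disjoint.

Extend the isotopies to $t\in\mathbb R$ by $\phi_v^{t+1}=\phi_v^tc_v$. Let $p$ be the number of nonempty words of length at most $N$. For $t=(t_v)\in\mathbb R^p$ put
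$$\Phi_i(t)=\prod_{|v|=i}\phi_v^{t_v},\qquad \Phi(t)=\Phi_N(t)\cdots\Phi_1(t).$$
Increasing $t_v$ by $1$ replaces $\Phi(t)$ by $\Phi(t)c_v$. Local sections $t_\alpha$ of $\mathbb R^p\to B=\mathbb R^p/\mathbb Z^p$ therefore give a $2$-patchwork
$$f_\alpha^b=\Phi(t_\alpha(b))^{-1}.$$

Each restriction $\Phi_i(t):P_{i-1}\to P_i$ depends only on the class $b$ of $t$. So we have a continuous family of based maps
$$\xi^b=\Phi(t)|_{\Sigma_\varnothing}:\Sigma_\varnothing\to P_N,\qquad b\in B.$$

**Step 4: this family is essential.** We use rational coefficients. Let $\Lambda=H^*(B)$, the exterior algebra on the coordinate classes $\theta_v$.

A family of based maps $P\to P'$ over $B$ induces a map $H_*(B)\otimes H_*(\Omega P)\to H_*(\Omega P')$. Dually, it induces a homomorphism of graded $\Lambda$-algebras
$$\Lambda\otimes H_*(\Omega P)\to\Lambda\otimes H_*(\Omega P').$$
This construction is homotopy invariant and respects fiberwise composition.

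By the Bott–Samelson theorem, $H_*(\Omega P_i)$ is the free associative algebra on degree one classes $x_u$, $|u|=i$. The Hopf class of $S_v^2$ corresponds to a nonzero multiple of $x_v^2$.

For $|u|=i-1$, the family $q_i\Phi_i|_{\Sigma_u}$ is the sum of the two loops in (b). These are supported on disjoint discs, so the family factors through $S^3\vee S^3$. Hence $\Phi_i$ induces
$$x_u\longmapsto a\,\theta_{u0}x_{u0}^2+a'\,\theta_{u1}x_{u1}^2,\qquad a,a'\ne0.$$
Since the $\theta_v$ anticommute,
$$x_u^2\longmapsto aa'\,\theta_{u0}\theta_{u1}\big(x_{u0}^2x_{u1}^2-x_{u1}^2x_{u0}^2\big).$$

Thus $\xi$ sends $x_\varnothing^2$ to a nonzero multiple of $\prod_v\theta_v$ times an iterated commutator of the distinct elements $x_v^2$, $|v|=N$. This commutator is nonzero: its lexicographically ordered monomial has coefficient $1$. So $\xi$ is not null-homotopic as a family of based maps.

**Step 5: no continuous approximation.** Let $M$ be a compact $n$-manifold, and fix a chart $\mathbb R^n\subset\operatorname{int}M$. Choose $\varepsilon>0$ so that the closed $\varepsilon$-neighborhood of $Q(1/4)$ lies in $Q(1/2)$, and that of $Q(1/2)$ lies in $Q(3/4)$.

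Rescale the whole construction by $1/N$ and extend the homeomorphisms by the identity. All supports now lie in $Q(2)$, so we obtain a $\delta_N$-patchwork in $H_\partial(M)$ with $\delta_N\to0$. Moreover, $\Sigma_\varnothing\subset Q(1/4)$ and $Q(3/4)\subset P_N$.

Suppose $F:B\to H_\partial(M)$ were a continuous $\varepsilon$-approximation. For $t$ over $b$, the homeomorphism $F^b\Phi(t)$ and its inverse move points by at most $\varepsilon$. Since $\Phi(t)$ preserves $P_N$, we get
$$F^b\xi^b(\Sigma_\varnothing)\subset Q(1/2),\qquad (F^b)^{-1}(Q(1/2))\subset\Phi(t)(Q(3/4))\subset P_N.$$
Contract $F^b\xi^b$ linearly to $F^b(o)$ inside $Q(1/2)$, and apply $(F^b)^{-1}$. This is a based null-homotopy of $\xi$ in $P_N$, contradicting Step 4.

Since $\varepsilon$ is independent of $N$, property (P) fails. This completes the proof of Theorem B. ∎
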